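\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Roman{thmI}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathcal O}
\newcommand{\sN}{\mathcal N}
\newcommand{\an}{{\rm an}}
\newcommand{\tp}{{\rm top}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\pet}{\textup{pro\'et}}
\newcommand{\CAT}{{\rm CAT}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}

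\begin{document}
\title[Contractibility]{Contractibility Is Not An Algebraic Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth affine fourfold over a number field whose space of complex points is diffeomorphic to $\R^8$ for one embedding of the field and has infinite fundamental group for another. This answers a question of Asok and {\O}stv{\ae}r. In particular, a smooth complex variety with trivial pro-\'etale fundamental group and trivial \'etale homotopy type need not be simply connected.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a connected scheme of finite type over $\C$. The homotopy type of $X^\an$ is defined using the topology of $\C$. The \'etale and pro-\'etale invariants of $X$ depend only on the scheme, so they are shared by all the conjugates $X^\sigma$, $\sigma\in\Aut(\C)$. Three comparison theorems relate the two kinds of invariants.
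\begin{itemize}
\item A.~Grothendieck \cite[Expos\'e XII]{SGA1} identified $\pi_1^\et(X)$ with the profinite completion of $\pi_1^\tp(X^\an)$.
\item M.~Artin and B.~Mazur \cite[\S12]{AM69} extended this to homotopy types: for normal $X$, the \'etale homotopy type is the profinite completion of $X^\an$.
\item J.-K.~Yu and L.~Zhang \cite{YZ22} constructed a homomorphism with dense image
\[
c_X\colon\pi_1^\tp(X^\an)\longrightarrow\pi_1^\pet(X)
\]
to the group of B.~Bhatt and P.~Scholze \cite{BS15}. They showed that the target classifies the algebraizable covering spaces of $X^\an$.
\end{itemize}

One would like to know how much topology these comparisons can lose. J.-P.~Serre \cite{Ser64} found conjugate varieties with different fundamental groups, and D.~Toledo \cite{Tol93} found smooth projective varieties for which $c_X$ is not injective. Recently W.~Hu and P.~Wu \cite{HW26} constructed smooth projective surfaces for which $c_X$ has infinite source and trivial target. Being projective, these surfaces still have non-trivial \'etale cohomology.

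The extreme case of the problem is whether algebraic geometry can recognize the homotopy type of a point. If $X^\an$ is contractible, then every conjugate of $X$ has the integral homology of a point and has no non-trivial finite covers. A.~Asok and P.~A.~{\O}stv{\ae}r \cite[\S3.2]{AO21} ask whether, for smooth varieties, contractibility itself is independent of the embedding of the ground field into $\C$. We show that it is not.

\begin{thmI}\label{thmI}{\rm(cf.~\ref{main})}
For every $n\geq4$ there are a number field $k$, two embeddings $\iota,\iota'\colon k\to\C$, and a smooth, affine, geometrically rational $k$-variety $X$ of dimension $n$ such that
\begin{enumerate}
\item $X_\iota^\an$ is contractible, and diffeomorphic to $\R^{2n}$;
\item $\pi_1^\tp(X_{\iota'}^\an)$ is a central extension of an infinite word hyperbolic group.
\end{enumerate}
\end{thmI}

For the second of these complex varieties, all three comparisons lose everything.

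\begin{thmI}\label{thmII}{\rm(cf.~\ref{comparison})}
There is a smooth affine complex fourfold $V$ such that $\pi_1^\pet(V)$ is trivial and the \'etale homotopy type of $V$ is contractible, while $\pi_1^\tp(V^\an)$ is infinite. Moreover, $c_{V'}$ is an isomorphism for some conjugate $V'$ of $V$.
\end{thmI}

The proof starts from a Belyi map $\beta\colon\PP^1\to\PP^1$ and the surface $U=\{(t,y):y\neq0,1,\beta(t)\}$, taken over the complement of $\beta^{-1}\{0,1,\infty\}$. We define a quotient $G$ of $\pi_1^\tp(U^\an)$ by killing certain loops at infinity. Four of these loops are attached to marked vertices of the dessin of $\beta$. In \S\S1--2 we realize a central extension of $G$ by an acyclic fourfold. In \S3 we show that $G$ is trivial if the marked vertices are the ends of two edges. In \S4 we show that $G$ is non-trivial if they are far apart. In \S5 we find a Galois conjugation which turns the first situation into the second.

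The modifications in \S1 adapt the surfaces of tom Dieck and Petrie \cite{tDP90} and N\'eron's dilatations \cite[\S3.2]{BLR90}, see also \cite{KZ99}. Section 4 uses the metrics of Deligne--Mostow \cite{DM86} and Thurston \cite{Thu98}, and Gromov's rotation families \cite{DGO17,Cou14}. Orbifolds with large cone angles along geodesic divisors are also the source of infiniteness in \cite{HW26}. There the finite quotients are removed by the arithmetic of higher rank lattices. Here they are absent because a conjugate variety is simply connected. Our construction says nothing about dimensions $2$ and $3$.

\subsection*{Notation and conventions.}
Varieties are over $\C$, and we write $\pi_1(X)$ for $\pi_1^\tp(X^\an)$. Homology has integer coefficients, and \emph{acyclic} means having the homology of a point. An \emph{arc} in $X$ is a holomorphic map from a small punctured disc $0<|z|\ll1$. Restricting it to a circle gives a conjugacy class in $\pi_1(X)$. A \emph{meridian} of a connected smooth divisor is the class of a transverse arc. If $E$ is a smooth divisor in a smooth connected variety $X$, then $\pi_1(X)$ is the quotient of $\pi_1(X\setminus E)$ by the meridians of the components of $E$.

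\section{Modifications Which Preserve Homology}

\begin{lem}\label{good}
Let $\pi\colon Z'\to Z$ be a smooth morphism of smooth varieties, of pure relative dimension. Call a smooth locally closed subvariety $T\subseteq Z$ \emph{good} if $\pi^{-1}(T)\to T$ is an isomorphism on homology.
\begin{enumerate}
\item If there is a smooth morphism $T\to C$ with good fibres, then $T$ is good. In particular, $T$ is good if the fibres of $\pi$ over $T$ are acyclic.
\item If $T'\subseteq T$ is smooth and closed, and $T'$ and $T\setminus T'$ are good, then $T$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d$ be the relative dimension, and let $\mathcal K$ be the cone of the trace map $R\pi_!\Z[2d]\to\Z$. By base change and Poincar\'e duality, $T$ is good if and only if $R\Gamma_c(T,\mathcal K|_T)=0$. Now use the Leray spectral sequence and the excision sequence for cohomology with compact supports.
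\end{proof}

\begin{lem}\label{roots}
Let $Z$ be a smooth connected affine variety. Let $f\in\sO(Z)$ be a function whose zero scheme $E$ is a smooth divisor with $Z\setminus E=C\times\Gm$, and let $\chi$ be the coordinate on $\Gm$. Suppose that we are given
\begin{itemize}
\item functions $h_1,\dots,h_l\in\sO(C)$ whose differences are units;
\item a unit $g=g_0\chi^d$, with $g_0\in\sO(C)^\times$ and $d>0$, such that each $gh_i/f$ is regular on $Z$;
\item positive integers $p_1,\dots,p_l$ such that $d,p_1,\dots,p_l$ are pairwise coprime.
\end{itemize}
Define $Z'\subseteq Z\times\A^{l+1}$, with coordinates $v_1,\dots,v_l,\eta$ on the second factor, by the polynomial equations
\begin{equation}\label{tdp}
\frac{(1+fv_i)^{p_i}-1}{f}=\eta-\frac{gh_i}{f}\qquad(1\leq i\leq l).
\end{equation}
Put $w_i=1+fv_i$ and $x=(1+f\eta)/g$. Then the following hold.
\begin{enumerate}
\item The map $Z'\to Z$ is smooth, and it is an isomorphism on homology.
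\item The zero scheme $E'$ of $fw_1\cdots w_l$ is smooth. It is the disjoint union of $E\times\A^1$, along whose components $1/x$ has the same orders as $g$, and of the connected divisors $\{w_i=0\}$, along which $x-h_i$ has order $p_i$.
\item We have $Z'\setminus E'\cong C'\times\Gm$ over $C'=\{(c,x)\in C\times\A^1:x\neq h_i(c)\text{ for all }i\}$. The functions $\chi,w_1,\dots,w_l$ have positive degree along the new factor $\Gm$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $E$ the equations read $p_iv_i=\eta-gh_i/f$. Hence $Z'\to Z$ is smooth along the preimage of $E$, which is $E\times\A^1$, and there $w_i=1+f\eta=1$. Away from $E$ we may use the $w_i$ and $x$ as coordinates, and \eqref{tdp} becomes
\[
w_i^{p_i}=g_0\chi^d(x-h_i)\qquad(1\leq i\leq l).
\]
At most one $w_i$ vanishes at any point. So $Z'\to Z$ is smooth here too, and $\{w_i=0\}$ is \'etale over $Z\setminus E$.

Put $P=p_1\cdots p_l$. By coprimality, the homomorphism $\Gm^{l+1}\to\Gm^l$, $(\chi,w)\mapsto(w_i^{p_i}\chi^{-d})_i$, has kernel $\Gm$, on which $\chi$ has degree $P$ and $w_i$ has degree $dP/p_i$. In particular it splits. The map $Z'\setminus E'\to C'$ is a pullback of this homomorphism, which gives (3). The same argument with the index $i$ omitted gives $\{w_i=0\}\cong C\times\Gm$, which completes (2).

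It remains to compare homology. By \ref{good}, it is enough to show for each $c\in C$ that $\chi\colon F\to\Gm$ is an isomorphism on homology, where $F$ is the preimage of $\{c\}\times\Gm$. The kernel above acts on $F$, and its orbits are the fibres of $x\colon F\to\C$. The orbit over $h_i(c)$ has stabilizer of order $p_i$, and the other orbits are free. Thus $F$ is homotopy equivalent to a circle to which we attach the mapping cylinders of maps $S^1\to S^1$ of degrees $p_1,\dots,p_l$. It follows that $H_j(F)=0$ for $j\geq2$, and that $H_1(F)$ has generators $o,o_1,\dots,o_l$ and relations $o=p_io_i$. This group is $\Z$, and the class $o$ of a free orbit is $P$ times a generator. Since $\chi$ has degree $P$ on $o$, we get (1).
\end{proof}

\begin{lem}\label{central}
Let $W$ be a smooth acyclic affine variety of dimension $d$, and let $\gamma_1,\dots,\gamma_l\colon\A^1\dashrightarrow W$ be rational maps, regarded as arcs at $0$. There is a smooth acyclic affine variety $X$, containing $W\times(\A^1\setminus\{1,\dots,l\})$ as a dense open subset, such that $\pi_1(X)$ is the largest quotient of $\pi_1(W)$ in which the $\gamma_i$ are central.
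\end{lem}

\begin{proof}
Consider first one arc $\gamma$. Let $\Spec A$ be a neighborhood of $z=0$ in $\A^1$ such that $\gamma$ is regular on $\Spec A[1/z]$. Let $I\subseteq\sO(W)\otimes A[1/z]$ be the ideal of the graph of $\gamma$. The module $I/I^2$ is free of rank $d$ over the principal ideal domain $A[1/z]$. So we can choose generators $x_1,\dots,x_M\in I$ of the $A[1/z]$-algebra $\sO(W)\otimes A[1/z]$ such that $x_j\in I^2$ for $j>d$. For $j>d$ we then have $x_j=Q_j(x_1,\dots,x_M)$, where $Q_j$ is a polynomial over $A[1/z]$ without constant or linear terms.

Put $x_j'=x_j/z^N$, and let $A'$ be the subring $A[x_1',\dots,x_M']$. For large $N$ we have
\[
x_j'=z^{-N}Q_j(z^Nx')\in zA'\qquad(j>d).
\]
Hence $A'/zA'$ is a quotient of $\C[x_1',\dots,x_d']$. The graph of $\gamma$ extends to the section $x'=0$ over $\Spec A$, so $A'/zA'\neq0$. As $A'$ is a domain of dimension $d+1$, the ring $A'/zA'$ has dimension $d$, and it is therefore the whole polynomial ring. Thus $\Spec A'$ is smooth over $\Spec A$. It is the constant family with fibre $W$ away from $0$, and its fibre over $0$ is $\A^d$.

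Apply this construction at $z=i$ to the arc $\gamma_i(z-i)$, for each $i$, and glue. We get a smooth affine morphism $X\to\A^1$ with acyclic fibres, so $X$ is acyclic by \ref{good}. The fundamental group of the given open subset is $\pi_1(W)\times F_l$, where $F_l$ is free on loops $u_i$ around the points $i$. The extended section is transverse to the fibre over $i$, so that fibre has meridian $(\gamma_i,u_i)$. Killing this element eliminates the generator $u_i$ and makes $\gamma_i$ commute with $\pi_1(W)$.
\end{proof}

\section{Belyi Maps Give Acyclic Fourfolds}

Let $\beta\in\overline\Q(t)$ be a non-constant function, unramified outside $\beta^{-1}\{0,1,\infty\}$. We call $S=\beta^{-1}\{0,1,\infty\}$ the set of \emph{vertices}, and we assume that $\infty\in S$. Put $B=\PP^1\setminus S$ and
\[
U=\{(t,y)\in B\times\A^1:\ y\neq0,\,1,\,\beta(t)\}.
\]
For $s\in S$ let $e_s$ be the ramification index. Let $t_s=t-s$ for $s\neq\infty$, let $t_\infty=1/t$, and put
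\[
\xi_s=\frac{y}{\beta}\quad\text{if }\beta(s)\in\{0,\infty\},\qquad
\xi_s=\frac{y-1}{\beta-1}\quad\text{if }\beta(s)=1.
\]

Let $\mu,\mu_0,\mu_1,\mu_\infty\in\pi_1(U)$ be meridians of the curves $y=\beta(t)$, $y=0$, $y=1$, $y=\infty$. Let $\nu_s$ be the class of the arc $(t_s,y)=(z,2)$. The punctured bidisc $0<|t_s|,|\xi_s-1|\ll1$ lies in $U$. Its fundamental group is free abelian on a loop $\tau_s$ around $t_s=0$ and a loop around $\xi_s=1$, the latter being conjugate to $\mu$. A product $\tau_s^n\mu^c$ is always formed in this group.

Fix positive integers $m$, $r$ and $n_s,c_s$ for $s\in S$, with the $n_s$ pairwise coprime. For distinct primes $p_0,p_1,p_\infty$ define
\begin{equation}\label{G}
G=\pi_1(U)\big/\big\langle\!\big\langle\,\mu^m,\ \ \mu_j^{p_j}\ (j=0,1,\infty),\ \ \nu_s^r,\ \ \tau_s^{n_s}\mu^{c_s}\ (s\in S)\,\big\rangle\!\big\rangle .
\end{equation}
If $\sigma\in\Aut(\C)$ fixes the coefficients of $\beta$, then it permutes $S$. We write $G_\sigma$ for the group defined in the same way, but with the pair $(n_s,c_s)$ attached to the vertex $\sigma(s)$.

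\begin{thm}\label{fourfold}
If $p_0,p_1,p_\infty$ are large enough in terms of the other data, there is a smooth rational affine fourfold $X$, defined over $\overline\Q$, with the following property. For every $\sigma\in\Aut(\C)$ fixing $\beta$, the variety $X^\sigma$ is acyclic and $\pi_1(X^\sigma)$ is a central extension of $G_\sigma$.
\end{thm}

\begin{proof}
First apply \ref{roots} to $Z=\A^1$, with $C$ a point, $f=\chi$ and $g=\chi^{n_\infty}$. For the $h_i$ take the finite vertices $s$, with exponents $n_s$. Write $t$ for the function $x$, and put $w_\infty=\chi$. We get a smooth acyclic affine surface $Z_1$, with disjoint connected smooth divisors $\Delta_s=\{w_s=0\}$ for $s\in S$. Their complement is $B\times\Gm$. The function $t_s$ has order $n_s$ along $\Delta_s$, and each $w_s$ has positive degree along $\Gm$.

Next we apply \ref{roots} to $Z_1$, with $f=\prod_sw_s$ and
\[
h_0=-\frac1\beta,\qquad h_1=\frac1{1-\beta},\qquad h_\infty=0 .
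\]
The substitution $x=1/(y-\beta)$ identifies $C'$ with $U$, and the curve $x=h_j$ with the curve $y=j$. Up to a function of $t$ which is invertible at $s$, we have $\xi_s-1=t_s^{\pm e_s}/x$, the sign depending on $\beta(s)$. Choose integers $N_s>e_sn_s$ such that $c_s'=N_s\pm e_sn_s$ is congruent to $c_s$ modulo $m$, and put $g=\prod_sw_s^{N_s}$. The pole of $h_j$ along $\Delta_s$ has order at most $e_sn_s$, so $gh_j/f$ is regular. The degree $d$ of $g$ is positive. Hence the lemma applies with the exponents $p_0,p_1,p_\infty$ as soon as these primes exceed $d$.

We obtain a smooth acyclic affine threefold $W\supseteq U\times\Gm$. Along $\Delta_s\times\A^1$ the functions $t_s$ and $\xi_s-1$ vanish to orders $n_s$ and $c_s'>0$. So by \ref{roots}~(2), the meridians of the boundary divisors project to the classes $\mu_j^{p_j}$ and $\tau_s^{n_s}\mu^{c_s'}$ in $\pi_1(U)$.

Finally choose $t_0\in B(\overline\Q)$, and apply \ref{central} to the arcs
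\[
(t,y)=(t_0,\beta(t_0)+z^m),\qquad(t_s,y)=(z^r,2)\quad(s\in S)
\]
in $U\times\{1\}\subseteq W$. Their classes are $\mu^m$ and $\nu_s^r$. The resulting fourfold $X$ is rational and acyclic, and $\pi_1(X)$ is a quotient of $\pi_1(U)\times\Z$. The factor $\Z$ and the classes of these arcs generate a central subgroup, and the quotient by this subgroup is $G$.

Each step can be carried out over $\overline\Q$. Applying $\sigma$ to the equations gives the same construction with the integers $n_s,c_s,N_s$ attached to $\sigma(s)$. This proves the statement for $X^\sigma$.
\end{proof}

\section{Adjacent Vertices Kill the Fundamental Group}

From now on the data in \eqref{G} have the following form. We choose coprime integers $a_1,a_2>1$ and four distinct \emph{marked vertices}
\[
b_1,b_2\in\beta^{-1}(0),\qquad b_1',b_2'\in\beta^{-1}(1),
\]
and we require that
\begin{equation}\label{marking}
m=a_1a_2,\qquad(n_s,c_s)=(1,a_i)\ \text{ for }s\in\{b_i,b_i'\},\qquad c_s=m\ \text{ for unmarked }s.
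\end{equation}
Two vertices are \emph{adjacent} if they are the ends of a component of $\beta^{-1}\big((0,1)\big)$.

\begin{lem}\label{edge}
If $b_i$ and $b_i'$ are adjacent, then $\mu^{a_i}$ is central in $G$.
\end{lem}

\begin{proof}
Let $t_0$ be the point with $\beta(t_0)=1/2$ on an edge joining them. Take a base point $(t_0,y_0)$ with $y_0$ close to $1/2$, and let $\mu$ be the small circle around $1/2$ in the fibre. Consider the following subsets of the fibre $\C\setminus\{0,\frac12,1\}$ over $t_0$:
\[
P_0=\{|y|<\tfrac34\}\setminus\{0,\tfrac12\},\qquad P_1=\{|y-1|<\tfrac34\}\setminus\{\tfrac12,1\}.
\]
Together, $\pi_1(P_0)$ and $\pi_1(P_1)$ generate the fundamental group of the fibre.

Let $T$ be the component of $\{0<|\beta|\leq1/2\}$ around $b_i$. It is a punctured disc containing $t_0$. The set of $(t,y)$ with $t\in T$, $|\xi_{b_i}|<3/2$ and $\xi_{b_i}\neq0,1$ lies in $U$. The coordinates $(t,\xi_{b_i})$ identify it with $T\times P_0$. In its fundamental group $\Z\times\pi_1(P_0)$, the relator $\tau_{b_i}\mu^{a_i}$ is conjugate to the product of a generator of $\Z$ and $\mu^{a_i}$. Therefore $\mu^{a_i}$ commutes with $\pi_1(P_0)$ in $G$. The same argument at $b_i'$ shows that it commutes with $\pi_1(P_1)$.

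A punctured tubular neighborhood of the curve $y=\beta(t)$ is the product of $B$ and a punctured disc. So the centralizer of $\mu$ in $\pi_1(U)$ maps onto $\pi_1(B)$. Since $U\to B$ is a fibre bundle, this centralizer and the group of the fibre generate $\pi_1(U)$.
\end{proof}

\begin{thm}\label{trivial}
Suppose that $b_i$ and $b_i'$ are adjacent for $i=1,2$. Suppose also that $r$ is prime to every $n_s$, and that no $p_j$ divides any $e_sn_s$. Then the variety $X$ of \ref{fourfold} is contractible.
\end{thm}

\begin{proof}
As $a_1$ and $a_2$ are coprime, $\mu$ is central in $G$ by \ref{edge}. Put $M=\A^1\setminus\{0,1\}$. Then $G/\langle\mu\rangle$ is a quotient of $\pi_1(B)\times\pi_1(M)$. In this product, $\nu_s$ is a loop around $s$ in the first factor and $\mu_j$ is a loop around $j$ in the second. Moreover $\tau_s$ is conjugate to $(\nu_s,\mu_j^{e_s})$, where $j=\beta(s)$.

Let $A_1,A_2\subseteq G/\langle\mu\rangle$ be the images of the two factors. Their intersection is central, and the quotient by it is the direct product of the images of $A_1$ and $A_2$. In that quotient the relation $\tau_s^{n_s}=1$ therefore gives both $\nu_s^{n_s}=1$ and $\mu_j^{e_sn_s}=1$. Combined with $\nu_s^r=\mu_j^{p_j}=1$, this kills every $\nu_s$ and every $\mu_j$. Hence $G/\langle\mu\rangle=A_1\cap A_2$ is abelian.

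It follows that $\pi_1(X)$ is solvable. It is also perfect, because $X$ is acyclic. So $X$ is simply connected and acyclic, hence contractible.
\end{proof}

\section{Distant Vertices Do Not}

We use the following form of the fundamental theorem on rotation families. It is \cite[Theorem 3.2]{Cou14} together with \cite[Theorem 3.2]{ACG18}, applied with the hyperbolicity constant shared by all $\CAT(-1)$ spaces.

\begin{lem}\label{rotation}
There is a constant $R>0$ with the following property. Let $\Gamma$ act by isometries on a $\CAT(-1)$ space $\tilde Y$. Let $\{(H_v,v)\}$ be a $\Gamma$-invariant family of subgroups $H_v\subseteq\Gamma$ and points $v\in\tilde Y$ such that
\begin{enumerate}
\item $d(x,hx)=2d(x,v)$ for all $h\in H_v\setminus\{1\}$ and $x\in\tilde Y$;
\item distinct points $v$ are at distance at least $R$.
\end{enumerate}
Let $K$ be the subgroup generated by the $H_v$. Then an element of $K$ which lies in no $H_v$ has no fixed point, and $\tilde Y/K$ is Gromov hyperbolic.
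\end{lem}

We now describe the local models of the space to which this will be applied. Let $\B\subseteq\C^2$ be the unit ball with the metric
\[
\cosh^2d(z,z')=\frac{|1-\langle z,z'\rangle|^2}{(1-|z|^2)(1-|z'|^2)},
\]
whose curvature lies in $[-4,-1]$. Let $\hat\B$ be the metric completion of the universal cover of $\B\setminus\{z_1z_2=0\}$. Its points have polar coordinates $(\rho_1,\phi_1,\rho_2,\phi_2)$, where $\phi_i\in\R$ is forgotten on the axis $L_i=\{\rho_i=0\}$. The two lines removed are totally geodesic and orthogonal, so $\hat\B$ is $\CAT(-1)$ by a theorem of Allcock \cite[\S3]{All00}. Let $\B(\theta_1,\theta_2)$ be the quotient of $\hat\B$ in which $\phi_i$ is taken modulo $\theta_i$.

\begin{lem}\label{model}
Let $\theta_1,\theta_2\geq35\pi$.
\begin{enumerate}
\item The space $\B(\theta_1,\theta_2)$ is $\CAT(-1)$.
\item Let $h$ be a rotation which adds to each $\phi_i$ an angle at distance at least $7\pi$ from $\theta_i\Z$. Then $d(x,hx)=2d(x,0)$ for all $x\in\B(\theta_1,\theta_2)$.
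\end{enumerate}
\end{lem}

\begin{proof}
Consider a geodesic in $\hat\B$ which misses $L_i$. The other axis is convex, being the fixed set of an isometry, so the geodesic meets it in an interval or not at all. The image in $\B$ thus consists of at most three geodesic segments. Along each of them $z_i$ is constant or moves injectively along a circle or a line. Hence $\phi_i$ changes by at most $6\pi$ in total.

Consequently, if $|\phi_i(x)-\phi_i(x')|\geq7\pi$, then the geodesic $[x,x']$ meets $L_i$. Rotations in $\phi_i$ fix $L_i$. So in this case no change of $\phi_i(x')$ can increase $d(x,x')$.

Now take five points of $\B(\theta_1,\theta_2)$. For each $i$, their angles leave a gap of length at least $7\pi$ in $\R/\theta_i\Z$. We can therefore lift the points so that their angles $\phi_i$ lie in an interval of length $\theta_i-7\pi$. Adding a non-zero multiple of $\theta_i$ to one of these angles puts it at distance at least $7\pi$ from the others. By the previous paragraph, the chosen lifts realize all distances between the five points. The space $\B(\theta_1,\theta_2)$ is a complete locally compact length space, hence geodesic, and the $\CAT(-1)$ inequality involves only five points. This proves (1).

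For (2), every geodesic from a lift of $x$ to a lift of $hx$ meets both axes. The map $(\rho_1,\rho_2)\colon\hat\B\to\B\cap\R^2$ does not increase distances. It sends such a geodesic to a loop in the positive quadrant which touches both sides. Let $p$ be the base point of this loop. Reflecting in the two sides unfolds the loop to a path from $p$ to $-p$. So its length is at least $2d(p,0)=2d(x,0)$. The reverse inequality is clear.
\end{proof}

Let $\overline M=\overline M_{0,5}$ be the moduli space of stable rational curves with marked points $z_1,\dots,z_5$, and let $D_{ij}$ be its ten boundary curves. For $0<\eps\leq1/10$ put
\[
\lambda_1=\lambda_2=\frac{1-\eps}2,\qquad\lambda_3=\lambda_4=\lambda_5=\frac{1+\eps}3,\qquad\alpha_{ij}=1-\lambda_i-\lambda_j .
\]
Then $\alpha_{12}=\eps$, and all other $\alpha_{ij}$ lie in $[1/6,1)$. We recall three facts from \cite{DM86,Thu98}.
\begin{itemize}
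\item Let $\omega=\prod(z-z_i)^{-\lambda_i}dz$. The area $A$ of the flat metric $|\omega|^2$ is a Hermitian form of signature $(1,2)$ in the periods of $\omega$. The periods give a multivalued local isomorphism from $M_{0,5}$ to $\B$, hence a metric on $M_{0,5}$. Its completion is $\overline M$.
\item In suitable holomorphic coordinates on $\overline M$, the map to $\B$ is $(x_1^{\alpha_{ij}},x_2)$ near a point lying only on $D_{ij}=\{x_1=0\}$. It is $(x_1^{\alpha_{ij}},x_2^{\alpha_{kl}})$ near $D_{ij}\cap D_{kl}$. This follows from the local form of the periods in \cite[\S9]{DM86}, since distinct eigenspaces of the local monodromy are orthogonal.
\item Let $\ell$ be the period along a short path from $z_1$ to $z_2$. Then
\begin{equation}\label{cap}
A=A'-\tfrac12\tan(\pi\lambda_1)\,|\ell|^2,
\end{equation}
where $A'$ has rank $2$ and signature $(1,1)$. Indeed, slit the flat sphere between $z_1$ and $z_2$, and insert two triangles with base $|\ell|$ and base angles $\pi\lambda_1$. The result has four cone points, and $A'$ is its area \cite[\S3]{Thu98}.
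\end{itemize}

Let $\sN\subseteq\overline M$ be the closure of the set of configurations with
\[
z_1=\infty,\qquad z_2=1,\qquad z_3+z_4+z_5=0,\qquad\max_{j\geq3}|z_j|\leq\tfrac1{10}.
\]
It is the blow-up of a ball in $\C^2$ at the origin, with exceptional curve $D_{12}$. Forgetting $z_2$ makes $\sN$ a disc bundle over $D_{12}\cong\overline M_{0,4}$. The other boundary curves meet $\sN$ in three fibres.

\begin{lem}\label{tube}
The distance from $D_{12}$ to $\partial\sN$ tends to infinity as $\eps\to0$.
\end{lem}

\begin{proof}
On $\sN\cap M_{0,5}$ we have $\omega=(z-1)^{-\lambda_1}\prod_{j\geq3}(z-z_j)^{-\lambda_3}dz$ and $\ell=\int_1^\infty\omega$. Let $\psi$ be the distance in $\B$ from the period point to the line $\ell=0$. This function is locally $1$-Lipschitz, and \eqref{cap} gives
\[
\sinh^2\psi=\tfrac12\cot(\pi\eps/2)\,|\ell|^2/A .
\]
As we approach $D_{12}$, the three points $z_j$ tend to $0$. Then $\ell$ stays bounded, while $A\to\infty$ by Fatou's lemma, because $6\lambda_3>2$. So $\psi\to0$.

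For real $z>1$ the integrand of $\ell$ has argument at most $1/8$ in absolute value. Hence $|\ell|$ is bounded below by a positive constant independent of $\eps$. On $\partial\sN$, some two of $z_3,z_4,z_5$ are at distance at least $1/10$, so at most two of them can come together. Since $4\lambda_3<3/2$ and $2\lambda_1<1$, the area $A$ is bounded on $\partial\sN$ independently of $\eps$. Therefore $\inf_{\partial\sN}\psi\to\infty$ as $\eps\to0$.
\end{proof}

Fix $R$ as in \ref{rotation}, and fix $\eps$ so that the distance in \ref{tube} is at least $R$. Identify $D_{12}\cong\overline M_{0,4}$ with $\PP^1$ by taking $(z_3,z_4,z_5)=(0,1,\infty)$. This puts a length metric on $\PP^1$. We give any branched cover of $\PP^1$, in particular the source of $\beta$, the pulled-back length metric.

\begin{thm}\label{nontrivial}
Suppose that the data \eqref{marking} satisfy the following conditions.
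\begin{enumerate}
\item The numbers $r$, $p_j$ and $e_sn_s$ are all at least $105$, and $a_1,a_2\geq18/\eps$.
\item For each marked vertex $s$ there is an open topological disc $\Omega_s\subseteq\PP^1$ which contains the ball of radius $R$ about $s$, no other marked vertex, and no vertex $s'$ with $n_{s'}>1$.
\end{enumerate}
Then $G$ is a non-trivial word hyperbolic group.
\end{thm}

\begin{proof}
Let $Y=\PP^1\times_{\overline M_{0,4}}\overline M$ be the base change by $\beta$ of the map forgetting $z_2$. Setting
\[
(z_1,\dots,z_5)=(\beta(t),y,0,1,\infty)
\]
identifies $U$ with the preimage of $M_{0,5}$. The boundary $Y\setminus U$ contains four sections, with meridians $\mu,\mu_0,\mu_1,\mu_\infty$. Call the first one $\Sigma$; it maps to $D_{12}$ by $\beta$. The rest of the boundary consists of the fibres $V_s\cup E_s$ over the vertices. Here $V_s$ has coordinate $y$ and meridian $\nu_s$, while $E_s$ has coordinate $\xi_s$ and meridian $\tau_s$. The map $Y\to\overline M$ has ramification index $e_s$ along both. The section $\Sigma$ meets $E_s$ in a point $q_s$.

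Give the four sections the multiplicities $m,p_0,p_1,p_\infty$, and give $V_s$ the multiplicity $r$. Give $E_s$ the multiplicity $n_s'$, where $n_s'=m/a_i$ for $s\in\{b_i,b_i'\}$ and $n_s'=n_s$ otherwise. This makes $Y$ a compact orbifold. To get a chart, take the coordinates $(x_1,x_2)$ on $\overline M$ recalled above and put $x_i=\zeta_i^{k_i}$. Here $k_i$ is the product of the multiplicity and the ramification index along $x_i=0$, and $k_i=1$ if this is not a boundary curve. This map lifts to $Y$. At $V_s\cap E_s$, where $Y$ has the form $t_s^{e_s}=x_1x_2$ up to a unit, the lift is $t_s=\zeta_1^r\zeta_2^{n_s'}$ up to a unit.

The orbifold fundamental group $\Gamma$ is the quotient of $\pi_1(U)$ by the meridians raised to their multiplicities. By \eqref{G} and \eqref{marking} we have $G=\Gamma/K$, where $K$ is normally generated by the four elements
\[
g_s=\tau_s\mu^{a_i}\qquad(s\in\{b_i,b_i'\},\ i=1,2).
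\]

Pull back the metric of $\overline M$ to the charts. The cone angle along a boundary curve over $D_{ij}$ is $2\pi k\alpha_{ij}$, where $k$ is the corresponding exponent. By (1) it is at least $35\pi$. So every chart is locally isometric to an open subset of one of the spaces in \ref{model}. By the Cartan--Hadamard theorem for orbifolds \cite[III.$\mathcal G$.2.15]{BH99}, the orbifold is developable. Its universal cover $\tilde Y$ is a proper $\CAT(-1)$ space, on which $\Gamma$ acts properly and cocompactly, and the stabilizers are the local groups of the charts.

Let $v\in\tilde Y$ lie over $q_s$, with $s\in\{b_i,b_i'\}$. Its stabilizer is $\langle\tau_s\rangle\times\langle\mu\rangle=\Z/n_s'\times\Z/m$. Let $H_v$ be the subgroup generated by $g_s$. The pairs $(H_v,v)$ form a $\Gamma$-invariant family, and the $H_v$ generate $K$. We check the two conditions of \ref{rotation}.

The element $g_s$ has order $n_s'$, and it rotates each of the two angles at $v$ by $1/n_s'$ of a full turn. These rotation angles are at least $2\pi e_s/6$ and $2\pi a_i\eps$, so both exceed $7\pi$. Hence \ref{model}~(2) gives $d(x,hx)=2d(x,v)$ for $h\in H_v\setminus\{1\}$ and $x$ near $v$. For arbitrary $x$, the path $[x,v]\cup[v,hx]$ is then a local geodesic, hence a geodesic. This is the first condition.

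Suppose that two points $v,v'$ of the family have $d(v,v')<R$, with $v$ over $q_s$. By the choice of $\eps$, the image of $[v,v']$ in $\overline M$ stays in $\sN$. The preimage of $\sN$ in $Y$ is a disc bundle over $\Sigma$, which meets the other boundary curves only in fibres. Its radial contraction onto $\Sigma$ is given in suitable orbifold charts by scaling one coordinate, so it lifts to $\tilde Y$. Therefore $v$ and $v'$ lie on the same component $\tilde\Sigma$ of the preimage of $\Sigma$.

This component is closed and connected. It is locally convex, being locally the fixed set of a rotation. Thus it is convex, and $[v,v']\subseteq\tilde\Sigma$. The image of $[v,v']$ in $\Sigma=\PP^1$ is a path of length less than $R$ from $s$ to a marked vertex. By (2) it stays in $\Omega_s$ and ends at $s$. Also by (2), the covering $\tilde\Sigma\to\Sigma$ is unbranched over $\Omega_s\setminus\{s\}$. A connected covering of a disc which is branched over a single point has only one point above it. So $v=v'$, and the second condition holds.

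The element $\mu_0\in\Gamma$ has order $p_0$ and fixes a curve in $\tilde Y$. It lies in no $H_v$, since a non-trivial element of $H_v$ fixes only $v$. By \ref{rotation} it does not lie in $K$, so $G\neq1$. Finally, $G$ acts properly and cocompactly on the proper hyperbolic length space $\tilde Y/K$, so it is word hyperbolic.
\end{proof}

\section{The Conjugate Varieties}

\begin{lem}\label{dessin}
There are a Belyi map $\beta$ as in \S2, marked vertices $b_1,b_1',b_2,b_2'$, and an automorphism $\sigma\in\Aut(\C)$ fixing $\beta$, such that
\begin{enumerate}
\item $b_i$ and $b_i'$ are adjacent for $i=1,2$;
\item the balls of radius $R$ about $\sigma(b_1),\sigma(b_1'),\sigma(b_2),\sigma(b_2')$ lie in four disjoint open discs, in which every vertex has ramification index $105$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbb H\to\PP^1$ be the quotient of the hyperbolic plane by the triangle group of type $(105,105,105)$, branched over $0,1,\infty$. The preimage of $\PP^1(\R)$ cuts $\mathbb H$ into triangles. The pulled-back metric is invariant under a cocompact group, so its closed balls are compact. Choose an edge over $[0,1]$, with ends $u_0$ over $0$ and $u_1$ over $1$. Choose a closed disc $\Omega$, made of triangles, whose interior contains this edge and the closed balls of radius $R$ about $u_0$ and $u_1$.

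Double $\Omega$ along its boundary, and extend the map to $\PP^1$ by complex conjugation on the second copy. We obtain a branched covering of $\PP^1$ by a sphere, branched only over $0,1,\infty$. By the Riemann existence theorem it is a rational function $\beta_0$. Choose the coordinate on the source so that $0,1,\infty$ are vertices on $\partial\Omega$. Then $\beta_0$ and all its vertices are defined over a number field $k_0$.

The only element of $k_0^\times$ which is an $N$-th power for all $N$ is $1$. Since $u_1\neq u_0$, we can choose $N\geq4$ such that $u_1/u_0$ is not an $N$-th power in $k_0$. Put
\[
\beta(t)=\beta_0(t^N).
\]
This is a Belyi map over $k_0$ which has $\infty$ as a vertex. The interior of $\Omega$ lifts to $N$ disjoint discs $\zeta\tilde\Omega$, indexed by the $N$-th roots of unity $\zeta$. Let $b_1,b_1'\in\tilde\Omega$ be the lifts of $u_0,u_1$. Then $\zeta b_1$ and $\zeta b_1'$ are adjacent, and $\zeta\tilde\Omega$ contains the balls of radius $R$ about both.

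By the choice of $N$ we have $b_1'/b_1\notin k_0$. So some $\sigma\in\Aut(\C/k_0)$ moves this number. This means that
\[
\sigma(b_1)=\zeta b_1,\qquad\sigma(b_1')=\zeta'b_1'
\]
with distinct $N$-th roots of unity $\zeta,\zeta'$. As $N\geq4$, there is an $N$-th root of unity $\kappa$ with $\sigma(\kappa)\notin\{1,\zeta/\zeta',\zeta'/\zeta\}$. Put $b_2=\kappa b_1$ and $b_2'=\kappa b_1'$. The conjugates of the four marked vertices lie in the discs indexed by $\zeta$, $\zeta'$, $\sigma(\kappa)\zeta$ and $\sigma(\kappa)\zeta'$, and these indices are distinct.
\end{proof}

\begin{thm}\label{main}
There are a smooth rational affine fourfold $X$, defined over $\overline\Q$, and $\sigma\in\Aut(\C)$ such that $X^\an$ is diffeomorphic to $\R^8$, while $\pi_1(X^\sigma)$ is a central extension of an infinite word hyperbolic group and has no non-trivial finite quotient.
\end{thm}

\begin{proof}
Take $\beta$, the marked vertices and $\sigma$ from \ref{dessin}. Put $n_s=1$ if $e_s\geq105$; this includes the marked vertices. For the remaining vertices let the $n_s$ be distinct primes greater than $105$. Let $r$ be a prime greater than $105$ and all the $n_s$. Let $a_1,a_2\geq18/\eps$ be distinct primes, and define $m$ and the $c_s$ by \eqref{marking}. Finally choose distinct primes $p_0,p_1,p_\infty$ which exceed all the $e_sn_s$ and are large enough for \ref{fourfold}. Let $X$ be the resulting fourfold.

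By \ref{dessin}~(1) and \ref{trivial}, $X$ is contractible. A contractible smooth affine variety of dimension $n\geq3$ is diffeomorphic to $\R^{2n}$, by the theorem of Dimca and Ramanujam, see \cite[\S3]{Zai99}.

The group $G_\sigma$ is defined by data of the same form, with marked vertices $\sigma(b_i),\sigma(b_i')$. Since $e_{\sigma(s)}=e_s$, these data still have $n_s=1$ whenever $e_s\geq105$. So \ref{dessin}~(2) shows that they satisfy the hypotheses of \ref{nontrivial}. Hence $G_\sigma$ is a non-trivial hyperbolic group, and $\pi_1(X^\sigma)$ is a central extension of it by \ref{fourfold}.

The schemes $X$ and $X^\sigma$ are isomorphic, so $\pi_1^\et(X^\sigma)=\pi_1^\et(X)=1$. By Grothendieck's comparison theorem, $\pi_1(X^\sigma)$ has no non-trivial finite quotient. In particular its non-trivial quotient $G_\sigma$ is infinite.
\end{proof}

Theorem \ref{thmI} follows by descending $X\times\A^{n-4}$ to a number field $k\subseteq\C$, with $\iota$ the inclusion and $\iota'=\sigma\circ\iota$.

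\begin{thm}\label{comparison}
Let $V=X^\sigma$, with $X$ and $\sigma$ as in \ref{main}. Then $\pi_1^\pet(V)=1$, and the \'etale homotopy type of $V$ is contractible. The map $c_V$ has infinite kernel, and no connected covering space of $V^\an$ of degree greater than one is algebraizable. On the other hand, $c_X$ is an isomorphism.
\end{thm}

\begin{proof}
As $X$ and $V$ are normal, their pro-\'etale and \'etale fundamental groups agree \cite[Lemma 7.4.10]{BS15}. So these groups are trivial. This gives the statements about $c_V$ and $c_X$, and the statement about covering spaces follows from \cite{YZ22}. The \'etale homotopy type of $V$ is that of $X$, which is the profinite completion of the contractible space $X^\an$ \cite[\S12]{AM69}.
\end{proof}

\begin{rmk}
\begin{enumerate}
\item Let $T$ be any connected scheme of finite type over $\C$. Then $(T\times X)^\an$ is homotopy equivalent to $T^\an$, while the comparison map of $(T\times X)^\sigma$ kills the infinite direct factor $\pi_1(V)$. So no condition on the homotopy type of a variety can force the comparison maps of its conjugates to be injective.
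\item The group $G_\sigma$ is an infinite hyperbolic group without non-trivial finite quotients. The existence of hyperbolic groups which are not residually finite was first proved in \cite{OAI26}. The argument above does not use that result.
\end{enumerate}
\end{rmk}

\end{document}
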